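\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Detached Shocks ahead of Cones]{Existence of Detached Shock Solutions ahead of Sharp and Blunted Cones for Steady Potential Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{detached shock, blunt body, cone, transonic shock, free boundary, comparison principle, potential flow}

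\begin{abstract}
We construct global detached shock solutions for steady potential flow past a prescribed sharp or blunted circular cone, in three dimensions and in every other dimension $n\ge2$, at every supersonic Mach number. The flow behind the shock is subsonic and tends to the strong conical flow at infinity. The shock-front is strictly convex, even when the nose of the body is not. A solution with a convex front and uniformly subsonic downstream flow exists if and only if the cone admits an attached conical shock with subsonic flow behind it. The proof treats the shock as the free boundary of a seepage problem and compares the solution with the whole family of conical transonic shocks.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

When a supersonic stream meets a blunt body, a curved shock stands ahead of the body (cf.\ \cite{CF}). Few existence theorems are known for such detached shocks, even for potential flow that is wholly subsonic behind the shock. Chen, Christoforou, and Jegdi\'c \cite{CCJ} constructed them ahead of a sharp wedge in a bounded domain. Bae and Xiang \cite{BX} obtained global solutions past a prescribed convex blunt wedge when the Mach number is sufficiently large; these tend to the strong oblique shock at infinity. Recently Elling \cite{E} obtained solutions that tend to the weak oblique shock, with no largeness of the Mach number, for wedges produced by a hodograph construction rather than prescribed. All these results are planar. For three-dimensional cones, the existence results known to us concern attached shocks; see \cite{ChFa} and its references. Here we solve the subsonic detached shock problem for prescribed sharp and blunted cones, with no restriction on the dimension or the Mach number.

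Write points of $\R^n$ as $(x,y)\in\R\times\R^N$, where $N=n-1\ge1$, and let $r=|y|$. The velocity potential $\varphi$ and the density $\rho$ satisfy
\begin{equation}\label{eq}
\nabla\cdot(\rho\nabla\varphi)=0,\qquad \tfrac12|\nabla\varphi|^2+i(\rho)=b_0,
\end{equation}
where $i'(\rho)=c^2/\rho$, $c^2=\rho^{\gamma-1}$, and $\gamma\ge1$. The second equation defines $\rho=\rho(|\nabla\varphi|^2)$. The mass flux $\cJ(V)=\rho(|V|^2)V$ has the derivative $\rho(I-c^{-2}V\otimes V)$, which is positive definite exactly when $|V|$ is less than the critical speed $c_*$. The upstream flow is $\varphi^-=u^-x$ with $u^->c_*$, density $\rho^->0$, and mass flux $m=\rho^-u^-$. Let $u^+\in(0,c_*)$ be the subsonic speed with the same mass flux.

The body is $\{x\ge B(r)\}$. We assume that, for some $\theta\in(0,\frac\pi2)$ and $r_0\ge0$,

\medskip
\noindent$(H)$\qquad $0\le B'\le\cot\theta$, \quad and \quad $B(r)=r\cot\theta$ for $r\ge r_0$,
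\medskip

\noindent and that the body is either the \emph{sharp cone} $B(r)\equiv r\cot\theta$, or a \emph{blunted cone}, for which $y\mapsto B(|y|)$ is $C^{1,1}$. Sphere-cones are included, and $B$ need not be convex.

\begin{definition}\label{def}
Let $f\in C^1([0,\infty))$ satisfy $f'(0)=0$ and $f<B$, and set
\[
S=\{x=f(r)\},\qquad \Omega=\{f(r)<x<B(r)\}.
\]
A function $\varphi(x,r)\in C^1(\overline\Omega)\cap C^2(\Omega)$ is a \emph{detached shock solution} with front $S$ if $\sup_\Omega|\nabla\varphi|<c_*$, equations \eqref{eq} hold in $\Omega$, the normal derivative of $\varphi$ vanishes at the regular points of the body, and
\begin{equation}\label{rh}
\varphi=\varphi^-,\qquad \cJ(\nabla\varphi)\cdot\nu=m\nu_1\qquad\text{on }S,
\end{equation}
where $\nu$ is the unit normal pointing into $\Omega$. We set $\varphi=\varphi^-$ ahead of $S$.
\end{definition}

The entropy condition $\rho>\rho^-$ on $S$ then holds automatically. From now on, vectors are written by their axial and radial components. We need two classical families of special solutions (cf.\ \cite{CF}).

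\begin{lemma}\label{polar}
There is $p_*>0$ such that the jump conditions across a front of slope $dx/dr=p\ge0$ have a subsonic solution $v(p)$ exactly when $p<p_*$. It is unique and smooth in $p$. Its speed $q(p)$ increases from $u^+$ to $c_*$, and $v_2(0)=0<v_2(p)$ for $p>0$.
\end{lemma}

\begin{proof}
Let $\nu=(1,-p)/\sqrt{1+p^2}$. The jump conditions give $v=u^-e_1-u^-\nu_1(1-\rho^-/\rho)\nu$, and the Bernoulli law becomes
\[
m^2\nu_1^2=\frac{2(i(\rho)-i(\rho^-))}{(\rho^-)^{-2}-\rho^{-2}}.
\]
The right side is the mean of $c^2(\sigma)\sigma^2$ over $(\rho^-,\rho)$ with respect to $\sigma^{-3}d\sigma$. It therefore decreases strictly as the speed increases, and it equals $m^2$ at the speed $u^+$. Smoothness follows from the implicit function theorem, since $D\cJ>0$.
\end{proof}

\begin{lemma}\label{cone}
For each $p\in(0,p_*)$ there is a conical flow $\varphi_p$ with the shock $x=pr$ past a cone of half-angle $\Theta(p)$. It is parametrized by $t\in[0,1]$ as follows. On the ray $x=a_p(t)r$ it has velocity $V_p(t)$ and mass flux $J_p(t)$, and $u^-x-\varphi_p=rz_p(t)$. Here $a_p(1)=p$, $a_p(0)=\cot\Theta(p)$, $z_p(1)=0$, $|V_p|\le q(p)$, and
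\begin{equation}\label{con}
\begin{aligned}
&J_{p,1}=mt+a_pJ_{p,2}, && a_p'=-\frac{m}{NJ_{p,2}}<0,\\
&z_p=(u^--V_{p,1})a_p-V_{p,2},\qquad && z_p'=(u^--V_{p,1})a_p'.
\end{aligned}
\end{equation}
These functions are smooth in $(p,t)$, and $a_p'\to-\infty$ uniformly as $p\to0$.
\end{lemma}

\begin{proof}
Let $a=x/r$, $e=(1,-a)$, and $J=\cJ(V)$. For $V=V(a)$, irrotationality and conservation of mass reduce to
\begin{equation}\label{ode}
\frac{dV}{da}=-\frac{(N-1)J_2}{e\cdot D\cJ(V)e}\,e,\qquad V|_{a=p}=v(p),
\end{equation}
and the potential is $r(aV_1+V_2)$. Put $t=J\cdot e/m$. Then $t=1$ at $a=p$, and $dt/da=-NJ_2/m$. As long as $t>0$, the speed is nonincreasing and $V_2$ is nondecreasing, so $J_2$ is nondecreasing. Hence $t$ reaches zero at a finite value of $a$, where the velocity is parallel to the ray. Taking $t$ as the variable gives \eqref{con}. Finally, for small $p$, \eqref{ode} gives $V_2\le v_2(p)e^{Ca}$, while $t\ge0$ gives $J_2\le C/a$. Thus $J_2\to0$ uniformly as $p\to0$.
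\end{proof}

In particular $\Theta(p)\to0$ as $p\to0$, so
\[
\cI:=\{\Theta(p):0<p<p_*\}
\]
is an interval with left endpoint $0$. It consists of the angles of those cones that admit a conical shock with subsonic flow behind it. For $\theta\in\cI$ put
\begin{equation}\label{s}
s:=\min\{p:\Theta(p)=\theta\}.
\end{equation}
Then $\varphi_s$ is the \emph{strong} conical flow, and $a_p(0)>\cot\theta>s$ for $0<p<s$.

\begin{theorem}\label{T1}
Let $n\ge2$, let $u^-$ be any supersonic speed, and let the body be the sharp cone with $\theta\in\cI$. For every $d>0$ there is a detached shock solution with $f(0)=-d$ such that
\begin{enumerate}
\item[(i)] $f$ is strictly convex, and $f'(r)\to s$ as $r\to\infty$;
\item[(ii)] $|\nabla\varphi|\le q(s)<c_*$ in $\Omega$, and $\nabla\varphi=0$ at the tip of the body;
\item[(iii)] $\nabla\varphi-\nabla\varphi_s\to0$ at infinity in $\Omega$, where $\nabla\varphi_s$ is continued by $v(s)$ into $\{x<sr\}$.
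\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
For every blunted cone with $\theta\in\cI$ there is $d_0>0$ such that the conclusions of Theorem \ref{T1} hold for every $d\ge d_0$.
\end{theorem}

The condition on the angle cannot be weakened.

\begin{theorem}\label{T3}
If a sharp or blunted cone has a detached shock solution with convex $f$, then $\theta\in\cI$.
\end{theorem}

\begin{remark}
For $n=2$, $\Theta(p)$ is the deflection angle. When $\gamma>1$, its maximum $\theta_c$ over the whole shock polar is attained at a subsonic state (see \cite[Section 4]{E}), so $\cI=(0,\theta_c]$. Thus Theorem \ref{T2} gives solutions of the problem of \cite{BX} for all Mach numbers and all angles up to and including detachment. It also shows that a convex shock does not require a convex body, a question left open in \cite{BX}. For $n\ge3$, \eqref{ode} shows that the flow keeps turning behind the shock, so $\cI$ contains $(0,\theta_c]$ and some larger angles.
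\end{remark}

\begin{remark}
We do not treat finite bodies, flows with supersonic regions behind the shock, or far fields of weak type, and we do not claim uniqueness for given $d$. For $n\ge3$ we do not prove that $\sup\cI$ is the largest angle of all conical flows, including those that are supersonic behind the shock.
\end{remark}

Our starting point is the idea of Chen and Yuan \cite{CY}, used also in \cite{LY}: compare an arbitrary transonic shock with a suitably placed special one, and use the jump conditions to exclude contact on the front. They used flat shocks to prove uniqueness. We use all conical shocks and all their translates to obtain the a priori estimates for existence. The comparison is made at equal values of the stream function, which turns it into a quasiregular map and makes it valid for weak solutions. It bounds the slope of the front, and hence the speed, and it yields convexity.

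Several other tools are borrowed. The subsonic truncation is due to Shiffman \cite{Sh}; see \cite{ChF} for its use with transonic shocks. The penalization in Step 3 below is that of Brezis, Kinderlehrer, and Stampacchia \cite{BKS} for the dam problem, and the cut-off argument for monotonicity in Step 4 follows Carrillo and Chipot \cite{CC}. Convexity of shocks has been proved by following chains of extrema in \cite{CFX,BX}; Step 6 is a related topological argument.

Sections 2, 3, and 4 contain the proofs of Theorems \ref{T1}, \ref{T2}, and \ref{T3}, in that order.

\section{Proof of Theorem \ref{T1}}

There are nine steps. Steps 1--8 are carried out for sharp and blunted cones together, with $d\ge1$ in the blunted case. Until Step 7 we work in the half-plane $\{(x,r):r>0\}$ with the measure $dx\,dr$, and we write $\{u_1,u_2\}=\p_xu_1\p_ru_2-\p_ru_1\p_xu_2$.

\medskip
\emph{Step 1. Weak formulation.}
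Fix $\bar q\in(q(s),c_*)$. Modify the function $\rho(q^2)$ for $q>\bar q$ so that it is smooth, $q\rho(q^2)$ has a positive derivative, and $\rho$ is constant for large $q$. We keep the notation $\cJ$ for the modified flux. Then $D\cJ$ is symmetric, bounded, and uniformly positive definite, and so is the derivative of the inverse map $\cV$. Also $\cV(J)=\omega(J)J$ with $\omega$ between two positive constants. The conical flows with $q(p)\le\bar q$ are unchanged.

To a function $t(x,r)$ we associate
\[
\psi=\frac mN\,t\,r^N,\qquad \Psi=\frac mN(1-t)r^N,\qquad
J=r^{1-N}(\psi_r,-\psi_x)=m\Big(t+\frac{rt_r}N,-\frac{rt_x}N\Big).
\]
Thus $\psi$ is the stream function, and $t=1$ upstream. Let $\beta=u^--u^+$. A \emph{flow} is a triple $(t,\chi,w)$ with $t,w\in H^1_{\rm loc}$, $0\le t,\chi\le1$, $\chi=0$ where $t<1$, and
\begin{equation}\label{flow}
\nabla w=u^-e_1-V,\qquad V:=\cV(J)+\beta\chi e_1 .
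\end{equation}
The potential is $\varphi=u^-x-w$. Taking the curl of \eqref{flow} gives
\begin{equation}\label{div}
\nabla\cdot(r^{1-N}\omega\nabla\psi)+\beta\chi_r=0,
\end{equation}
so $t$ is continuous by De Giorgi's theorem. We call $\{t<1\}$ the \emph{wet} set and $\{t=1\}$ the \emph{dry} set. Almost everywhere on the dry set, $J=me_1$ and $\nabla w=\beta(1-\chi)e_1$.

Where $\chi=0$, the field $\cV(J)-\cV(me_1)$ is curl-free. So $\Psi\ge0$ solves a homogeneous, locally uniformly elliptic equation there, and Harnack's inequality applies. Since $\Psi_r=r^{N-1}(m-J_1)$ and $\cV(me_1)=u^+e_1$, \eqref{flow} also gives
\begin{equation}\label{wPsi}
\{w,\Psi\}=r^{N-1}(u^+e_1-\cV(J))\cdot(me_1-J)+\beta(1-\chi)\Psi_r\ge\beta(1-\chi)\Psi_r .
\end{equation}
A flow \emph{has the front} $f$ if $f$ is Lipschitz, $t=\chi=1$ and $w=0$ for $x<f(r)$, and $t<1$ for $x>f(r)$.

We shall use the following fact. Let $D$ be a bounded Lipschitz domain and $\Gamma\subset\p D$ a closed set.

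\medskip
\noindent$(F)$\quad If $u_1\in H^1(D)\cap C(\overline D)$ vanishes on $\Gamma$, and $u_2\in H^1(D)$ has zero trace on $\p D\setminus\Gamma$, then $\int_D\{u_1,u_2\}=0$.
\medskip

\noindent Indeed, after truncating small values we may assume that $u_1=0$ near $\Gamma$. A cut-off then puts $u_2$ in $H^1_0(D)$ without changing the integrand.

\medskip
\emph{Step 2. Comparison with conical shocks.}
For a flow and $p>0$ with $q(p)\le\bar q$, define
\[
Y_p=x-r\,a_p(t),\qquad Z_p=w-r\,z_p(t).
\]
Thus $Y_p$ is the axial displacement between corresponding streamlines of the flow and of $\varphi_p$. With $V_p$ and $J_p$ evaluated at $t(x,r)$, \eqref{con} gives
\[
J_{p,2}\nabla Y_p=(J_{p,2}-J_2,\ J_1-J_{p,1}),\qquad
\nabla Z_p=V_p-V+(u^--V_{p,1})\nabla Y_p .
\]
Hence $J_{p,2}\{Y_p,Z_p\}=(V-V_p)\cdot(J-J_p)$. By the uniform monotonicity of $\cV$ and the formulas on the dry set, almost everywhere
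\begin{equation}\label{jac}
\begin{aligned}
&|\nabla Y_p|^2+|\nabla Z_p|^2\le C_p\{Y_p,Z_p\}&&\text{on the wet set},\\
&\nabla Y_p=(1,-p),\quad \{Y_p,Z_p\}=p\beta(1-\chi)\ge0\quad&&\text{on the dry set}.
\end{aligned}
\end{equation}

\begin{lemma}\label{open}
Let a flow have the front $f$ and a connected wet set.
\begin{enumerate}
\item[(a)] Unless $Y_p$ is constant on the wet set, its restriction to the wet set and the front has no local extremum at an interior point of either.
\item[(b)] If $f'=p>0$ on an interval, then $Y_p$ is constant and $Z_p=0$ on the wet set.
\item[(c)] $f$ is not constant on any interval.
\end{enumerate}
\end{lemma}

\begin{proof}
On the front, $Y_p=f(r)-pr$ and $Z_p=0$. Flatten the front by $(x,r)\mapsto(x-f(r),r)$, and reflect $Y_p$ evenly and $Z_p$ oddly. By \eqref{jac}, the resulting map $(Y_p,Z_p)\in H^1_{\rm loc}$ is quasiregular. A planar quasiregular map is a holomorphic function composed with a homeomorphism \cite[Section 5.5]{AIM}. So it is either constant, or open and discrete. This proves (a) and (b).

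If $f$ is constant on an interval, then $\Psi$ is smooth up to that part of the front, and $\Psi_x>0$ there by the Hopf lemma. Hence $w_r=-\omega r^{1-N}\Psi_x<0$, which contradicts $w=0$ on the front.
\end{proof}

\begin{lemma}\label{cross}
For $0<p<s$ and $|\delta|$ sufficiently small, depending on $p$, the set $\{t:a_s(t)-a_p(t)>\delta\}$ is an interval $(t_\delta,1]$.
\end{lemma}

\begin{proof}
By \eqref{s}, $a_s-a_p$ is negative at $t=0$ and positive at $t=1$. At a double zero, \eqref{con} shows that the two conical flows have the same velocity on the same ray. They would then coincide by \eqref{ode}, which is false. So all zeros are simple, and their number does not depend on $p\in(0,s)$. For small $p$ the function $a_s-a_p$ is increasing, by Lemma \ref{cone}. Thus there is exactly one zero, it is simple, and the claim follows.
\end{proof}

\emph{Step 3. A problem in a bounded domain.}
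For $R>\max\{1,r_0\}$ put $H=sR+d+1$, $L=H+1$, and
\[
D=\{0<r<R,\ -L<x<B(r)\}.
\]
For $h\in[0,H]$ define $t^h$ by $x+h=ra_s(t^h)$ in the sector $sr\le x+h\le r\cot\theta$. Extend it by $1$ to the left of the sector and by $0$ to the right. Let $\Psi^h$ be the associated function. Its flux is bounded, and $t^h=0$ on the body because $B(r)\ge r\cot\theta$.

Let $\Gamma_1$ be the closed arc of $\p D$ formed by the body and $\{r=R,\ x\ge sR-h\}$. Let $\Gamma_0$ be the closure of the rest of $\p D$. It contains the axis, and $\Psi^h=0$ on it. To fix the position of the shock we shall use
\[
F(\chi)=R\int_{D\cap\{r<1/R\}}\chi\;-L+d,
\]
and the nearest-point projection $\Pi:\R\to[0,H]$.

\begin{lemma}\label{exist}
There are $h\in[0,H]$ and a flow in $D$ with $\Psi-\Psi^h\in H_0^1(D)$, $\Psi\in C(\overline D)$, and $h=\Pi(h+F(\chi))$, such that
\begin{equation}\label{ineq}
\int_D\{w,\zeta\}\le0\quad\text{if }\ 0\le\zeta\in H^1(D)\cap C(\overline D),\ \ \zeta|_{\Gamma_1}=0 .
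\end{equation}
Moreover, with $C$ independent of $R$, $d$, $x_0$, and $\ell$,
\begin{equation}\label{L2}
\int_{D\cap\{r<\ell,\ |x-x_0|<\ell\}}|V|^2\le C\ell^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cH=\{\zeta\in H_0^1(D):\int r^{1-N}|\nabla\zeta|^2<\infty\}$. For $0<\eps<1$ put
\[
\chi_\eps(t)=\min\{1,(1-(1-t)/\eps)_+\}.
\]
Given $(\hat\Psi,\hat h)\in L^2(D)\times[0,H]$, let $\chi=\chi_\eps(\hat t)$. By strong monotonicity there is a unique $\Psi\in\Psi^{\hat h}+\cH$ such that $V=\cV(J)+\beta\chi e_1$ satisfies
\begin{equation}\label{weak}
\int_D(V_1\zeta_r-V_2\zeta_x)=0\qquad\text{for all }\zeta\in\cH .
\end{equation}
The map $(\hat\Psi,\hat h)\mapsto(\Psi,\Pi(\hat h+F(\chi)))$ is continuous, and its range is bounded in $H^1(D)\times\R$. By Schauder's theorem it has a fixed point. Define $w$ by \eqref{flow}; then \eqref{wPsi} holds.

Constant vectors satisfy \eqref{weak}. Testing with the negative parts of $\Psi$ and of $\psi$, on whose supports $\chi=1$ and $\chi=0$ respectively, we get $0\le t\le1$. Next we test with $\xi^2(\Psi-\Psi^h)$, where $\xi$ is a cut-off function at scale $\ell$ supported where $r$ is comparable to $\ell$. Since $|\Psi-\Psi^h|\le Cr^N$, this bounds the mean of $|V|^2$ on each square whose side is comparable to its distance from the axis. Summing over such squares gives \eqref{L2}.

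Let $\zeta\ge0$ be Lipschitz and vanish on $\Gamma_1$, and let $\eta_\kappa=\min\{\Psi/\kappa,1\}$. Then $\zeta\eta_\kappa\in\cH$, so \eqref{weak} and \eqref{wPsi} give
\begin{equation}\label{cut}
\int_D\eta_\kappa\{w,\zeta\}=-\int_D\zeta\{w,\eta_\kappa\}\le-\beta\int_D\zeta(1-\chi)\p_r\eta_\kappa .
\end{equation}
Put
\[
G_\kappa=\frac1\kappa\int_0^{\min\{\Psi,\kappa\}}\min\Big\{1,\frac{N\sigma}{m\eps r^N}\Big\}\,d\sigma .
\]
The integrand is nonincreasing in $r$ and equals $1-\chi$ at $\sigma=\Psi$. Hence $(1-\chi)\p_r\eta_\kappa\ge\p_rG_\kappa$. Also $G_\kappa=0$ on $\Gamma_0$, and $G_\kappa\to0$ boundedly as $\kappa\to0$. So the right side of \eqref{cut} is at most $\beta\int\zeta_rG_\kappa\to0$. Since $\nabla w=0$ a.e.\ on $\{\Psi=0\}$, we obtain $\int_D\{w,\zeta\}\le0$.

Now let $\eps\to0$, and mark the solutions just found by the index $\eps$. Along a subsequence $h_\eps\to h$, $\Psi_\eps\rightharpoonup\Psi$ in $H^1(D)$, $V_\eps\rightharpoonup V$ in $L^2(D)$, and $\chi_\eps(t_\eps)\rightharpoonup\chi$. As $0\le(1-t_\eps)\chi_\eps\le\eps$, we have $\chi=0$ where $t<1$, and so $\chi\Psi_r=0$ a.e. Let $X_\eps(t)=\int_0^t\chi_\eps\in[0,\eps]$. Then
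\[
\chi_\eps\p_r\Psi_\eps=mr^{N-1}(1-t_\eps)\chi_\eps-\frac mNr^N\p_rX_\eps(t_\eps)\to0
\]
in distributions. Testing \eqref{weak} with $\xi(\Psi_\eps-\Psi)$, $0\le\xi\in C_c^\infty(D)$, and using monotonicity, we get $J_\eps\to J$ in $L^2_{\rm loc}$. Thus the limit is a flow.

The relation for $h$ and \eqref{L2} pass to the limit. So does \eqref{ineq} for Lipschitz $\zeta$ vanishing near $\Gamma_1$, and the general case follows by truncation and mollification. Continuity of $\Psi$ follows from \eqref{div} and \cite[Theorems 8.24 and 8.29]{GT} for $r>0$, and from $0\le\Psi\le Cr^N$ at the axis.
\end{proof}

Since $r|\nabla t|\le C(1+|J|)$, the functions $w$, $Y_p$, $Z_p$ belong to $H^1(D)$. The functions $Y_p$ and $rz_p(t)$ are continuous on $\overline D$, and $Y_p=x$ on the axis. As $rz_p(t)=0$ on $\Gamma_0$, $(F)$ and \eqref{ineq} give
\begin{equation}\label{ineqZ}
\int_D\{Z_p,\zeta\}\le0\qquad\text{for all $\zeta$ as in \eqref{ineq}.}
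\end{equation}
Traverse $\Gamma_1$ counterclockwise, starting from the tip of the body. Along it,
\begin{equation}\label{data}
Y_p=\begin{cases}
B(r)-ra_p(0)&\text{on the body},\\
x-Ra_p(0)&\text{on $r=R$, as $x$ decreases to }R\cot\theta-h,\\
R(a_s-a_p)(t)-h&\text{on $r=R$, as $t$ increases from $0$ to $1$}.
\end{cases}
\end{equation}
By $(H)$, $Y_p$ is nonincreasing on the first two parts if $p\le s$. In particular $Y_s$ is nonincreasing on all of $\Gamma_1$, and $Y_s\ge-h$ there.

\medskip
\emph{Step 4. The front is a graph with slope in $[0,s]$.}
In this step we write $Y=Y_s$ and $Z=Z_s$.

\smallskip
(i) For $0\le\zeta\in C_c^\infty(D)$, \eqref{cut} holds for the limit flow as well, now with $(1-\chi)\p_r\eta_\kappa=\p_r\eta_\kappa$. Letting $\kappa\to0$ gives $\int_{\rm wet}\{w,\zeta\}\le\beta\int_{\rm wet}\zeta_r$. On the dry set $\{w,\zeta\}=\beta(1-\chi)\zeta_r$, and $\int_D\{w,\zeta\}=0$. Hence $\int(1-\chi)\zeta_r\ge0$, that is,
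\begin{equation}\label{chir}
\chi_r\ge0 .
\end{equation}
The sections $\{x=\text{const}\}$ of $D$ are intervals ending on $r=R$, because $B$ is nondecreasing. By \eqref{chir}, $\chi=0$ in a thin strip below any wet point, and by Harnack's inequality this strip is wet. So the dry part of each section is an interval ending on $r=R$. It is empty if $x>sR-h$, by the boundary values.

\smallskip
(ii) Take $\zeta=(-h-Y)_+$ in \eqref{ineqZ}. This gives $\int_{\{Y<-h\}}\{Y,Z\}\le0$. By \eqref{jac}, $\chi=1$ on the dry part of $\{Y<-h\}$, and $Y$ is locally constant on its wet part.

The wet part is in fact empty. Starting from one of its points, move in the direction $e_1$. While $Y$ stays constant, $t$ decreases, so we stay in the wet part. We therefore reach the body with $Y<-h$, which is impossible.

As $Y\le x-sr$, the region $\{x<sr-h\}$ is dry and $\nabla w=0$ there. We normalize $w=0$ in this region. Since $w_r=0$ a.e.\ on the dry set, (i) shows that $w=0$ a.e.\ on the whole dry set. Consequently $\chi$ is the characteristic function of the dry set, and $Z=0$ on that set.

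\smallskip
(iii) We claim that $Z\ge0$. For smooth $\zeta\ge0$ supported near the open axis segment, \eqref{ineq} reads $\int w\zeta_x\,dx\le0$ on the axis. So the trace of $w$ there is nondecreasing, and it vanishes near $x=-L$. Hence $Z_-=\max\{-Z,0\}$ has zero trace on $\Gamma_0$. By $(F)$ we may replace $Y$ by a Lipschitz function with the same values on $\Gamma_1$. Green's formula then gives
\[
-\int_{\{Z<0\}}\{Y,Z\}=\int_D\{Y,Z_-\}=-\int_{\Gamma_1}Z_-\,dY\ge0 .
\]
The set $\{Z<0\}$ is wet. So \eqref{jac} gives $\nabla Z_-=0$, and $Z_-=0$.

\smallskip
(iv) Let $0\le\zeta\in C_c^\infty(D)$ and $\eta=\min\{Z/\kappa,1\}$. Since $\int\{Y,\zeta\eta\}=0$ and $\{Y,\eta\}\ge0$, we have $\int\eta\{Y,\zeta\}\le0$. Letting $\kappa\to0$ and using $\int_D\{Y,\zeta\}=0$, we find $\int_{\{Z=0\}}\{Y,\zeta\}\ge0$. On the wet part of $\{Z=0\}$, \eqref{jac} gives $\nabla Y=0$ a.e. On the dry set, $\{Y,\zeta\}=s\zeta_x+\zeta_r$. Therefore
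\begin{equation}\label{chis}
s\chi_x+\chi_r\le0 .
\end{equation}
For $r>0$, $\chi$ vanishes near the body, so \eqref{chir} and \eqref{chis} persist when $\chi$ is extended by zero into the body. They show that $\chi$ is the characteristic function of a set $\{x<f(r)\}$ with
\[
0\le f'\le s .
\]
By Harnack's inequality, the flow has the front $f$. By (i) and (ii), $f(r)\ge sr-h$ and $f(R)=sR-h$.

\smallskip
(v) Now $F(\chi)=d+R\int_0^{1/R}f\,dr$. If $h=0$, then $f\ge0$ and $F>0$. If $h=H$, then $f\le-d-1$ and $F<0$. Both cases contradict $h=\Pi(h+F)$. So $0<h<H$ and $F=0$, which gives
\[
-d-s/R\le f(0)\le-d .
\]
The wet set $\Omega_R$ is thus a Lipschitz Jordan domain, bounded by the front, a segment of the axis, and $\Gamma_1$. No $Y_p$ is constant on it, since $Y_p=x$ on the axis.

\medskip
\emph{Step 5. Passage to the unbounded domain.}
A \emph{global flow} is a flow in $\{r>0,\ x<B(r)\}$ with $t=0$ on the body and with a front satisfying $f(0)\le0$ and $0\le f'\le s$. The dilation by $\lambda$ replaces $t$ and $\chi$ by $t(\lambda\,\cdot)$ and $\chi(\lambda\,\cdot)$, and $w$, $f$, $B$ by $w(\lambda\,\cdot)/\lambda$, $f(\lambda\,\cdot)/\lambda$, $B(\lambda\,\cdot)/\lambda$. It preserves global flows.

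By \eqref{div} and $0\le t,\chi\le1$, all global flows satisfy \eqref{L2} and scale-invariant H\"older estimates for $t$ in $\{r>0\}$, up to the body. Hence a sequence of global flows with convergent bodies and bounded $f(0)$ has a subsequence that converges to a global flow. Here $f$ and $t$ converge locally uniformly, $w$ converges weakly in $H^1_{\rm loc}$, and the convergence is smooth in the wet set.

In the same way, for some $R_j\to\infty$ the flows of Step 4 converge to a global flow with $f(0)=-d$. We may assume that $h_j/R_j\to\delta\in[0,s]$. We claim that
\begin{equation}\label{small}
h_j/R_j\to0 .
\end{equation}

For $0<p<s$, let $\cA_p$ be the class of global flows past the sharp cone with $f(0)=0$ and $Y_p\le0$ on the wet set. It is compact and invariant under dilations. Suppose that $\delta>0$, and choose $p<s$ with $|a_s-a_p|\le\delta/2$. For large $j$, \eqref{data} gives $Y_p\le B(0)$ on $\Gamma_1$, and the same bound holds on the axis. By Lemma \ref{open}(a) it holds in $\Omega_{R_j}$, and hence for the limit flow. Dilating that flow by $\lambda\to\infty$, we obtain a member of $\cA_p$. So \eqref{small} follows once we show that every $\cA_p$ is empty.

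The set $E=\{p\in(0,s):\cA_p\ne\emptyset\}$ is closed in $(0,s)$, by compactness. Let $p\in E$. For each flow in $\cA_p$ we have $Y_p=r(\cot\theta-a_p(0))<0$ on the cone. By Lemma \ref{open}(a), $Y_p<0$ on the whole segment $\{r=1,\ f(1)\le x\le\cot\theta\}$. Compactness and dilation invariance now give $\delta_p>0$ with $Y_p\le-\delta_pr$ for all these flows. Thus $\cA_p\subset\cA_{p'}$ for $p'$ near $p$, and $E$ is open.

If $E\ne\emptyset$, then $E=(0,s)$. A flow in $\cA_p$ has $0\le f\le pr$. Letting $p\to0$, we obtain a global flow with $f\equiv0$, contrary to Lemma \ref{open}(c). This proves \eqref{small}.

\medskip
\emph{Step 6. Convexity of the front.}
Suppose that the limit $f$ is not convex. Then there are $0<r_1<r_2<r_3$, $p\in(0,s)$, and $k\in\R$ such that $f(r)-pr$ is less than $k$ at $r_1$ and $r_3$, and greater than $k$ at $r_2$. The same holds for the $j$-th front when $j$ is large. Let $P_1,P_2,P_3$ be the corresponding points of that front. In $\overline{\Omega_{R_j}}$, let $W_1$ and $W_3$ be the components of $\{Y_p<k\}$ containing $P_1$ and $P_3$, and let $W_2$ be the component of $\{Y_p>k\}$ containing $P_2$. These sets are relatively open and path-connected.

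Both $W_1$ and $W_3$ meet $\Gamma_1$. Indeed, if $W_i$ did not, take $\zeta=k-Y_p$ on $W_i$ and $\zeta=0$ elsewhere in $\overline{\Omega_{R_j}}$. Extend $\zeta$ to a nonnegative function in $H^1(D)\cap C(\overline D)$. Since $Z_p=0$ on the dry set, \eqref{ineqZ} gives $\int_{W_i}\{Y_p,Z_p\}\le0$. So $Y_p$ is constant on $W_i$, contrary to Lemma \ref{open}(a). By the same lemma, the maximum of $Y_p$ over $W_2$ is attained on the axis or on $\Gamma_1$.

We can therefore join $P_i$ within $W_i$ to a boundary point $Q_i$, where $Q_1,Q_3\in\Gamma_1$ and $Q_2$ lies on the axis or on $\Gamma_1$. The second path is disjoint from the other two. In a closed Jordan domain, two paths with interlaced endpoints on the boundary must meet. Hence $Q_1,Q_2,Q_3$ lie on $\Gamma_1$ in this counterclockwise order, and
\[
Y_p(Q_1)<k,\qquad Y_p(Q_2)>k,\qquad Y_p(Q_3)<k .
\]
As $Y_p$ is nonincreasing on the first two parts in \eqref{data}, $Q_2$ and $Q_3$ lie on the third. There $Y_p>k$ means $a_s-a_p>(k+h_j)/R_j$. For large $j$, by \eqref{small} and Lemma \ref{cross}, this inequality persists from $Q_2$ to the end of $\Gamma_1$. This contradicts $Y_p(Q_3)<k$. Thus $f$ is convex.

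By Lemma \ref{open}(b) and (c), $f$ is affine on no interval, since $Y_p=x$ on the axis. So $f$ is strictly convex.

\medskip
\emph{Step 7. Regularity and the jump conditions.}
We now regard $\varphi$ and $w$ as functions on $\R^n$, and use the notation $\Omega$ and $S$ of Definition \ref{def}. They belong to $H^1_{\rm loc}$, by \eqref{L2}. For $\zeta\in C_c^\infty(\R^n)$, averaging over the orthogonal group in $y$ reduces $\int_{\{x<B\}}J\cdot\nabla\zeta$ to a multiple of $\iint\{\zeta,\psi\}\,dx\,dr$. This vanishes because $\psi=0$ on the axis and on the body. Thus $\varphi$ is a weak solution of $\nabla\cdot\cJ(\nabla\varphi)=0$ in $\Omega$ with the slip condition, and
\begin{equation}\label{flux}
\text{the field equal to $\cJ(\nabla\varphi)$ in $\Omega$ and to $me_1$ upstream is divergence-free.}
\end{equation}

We use the standard regularity theory for this uniformly elliptic equation; see \cite[Chapters 8 and 13]{GT} and \cite[Theorem 2]{L}. Weak solutions are smooth in the interior and up to smooth parts of the wall. In the interior and near a $C^{1,1}$ wall, the $C^\alpha$ norm of the gradient in a ball is bounded in terms of its $L^2$ norm in the doubled ball. In particular $A_{ij}\p_{ij}w=0$ in $\Omega$, with $A=D\cJ(\nabla\varphi)$.

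For $P\in\Omega$, let $\ell=c_0|P|$ in the sharp case and $\ell=c_0(1+|P|)$ in the blunted case. Since $B(r)-f(r)\ge d+(\cot\theta-s)r$, we can fix $c_0$ so small that the ball of radius $4\ell$ about $P$ does not meet both $S$ and the body. At this scale the body is uniformly $C^{1,1}$, and the mean of $|\nabla\varphi|^2$ is bounded by \eqref{L2}.

If $\dist(P,S)\ge\ell$, the estimates just quoted bound $\nabla\varphi(P)$. Otherwise, the local maximum principle and $w|_S=0$ give $|w|\le C\ell$ in the ball of radius $3\ell$. The set $\{x>f(|y|)\}$ is convex, so the exterior sphere barrier gives $|w|\le C\dist(\cdot,S)$ in the ball of radius $\ell$, and the interior gradient estimate applies. In all cases
\begin{equation}\label{lip}
|\nabla\varphi|\le C\quad\text{in }\Omega,\qquad\text{with $C$ independent of $d$.}
\end{equation}

Blow up at a point of $S$. A limit is a Lipschitz solution $w$ in the tangent cone $K$ of the convex set $\{x>f(|y|)\}$. It vanishes on $\p K$ and satisfies \eqref{flux}.

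Suppose that $K$ is not a half-space. Then it lies in a wedge $\{|\vartheta|\le\vartheta_0\}$ with $\vartheta_0<\frac\pi2$, where $(\varrho,\vartheta)$ are polar coordinates about the edge. Fix $1<\mu<\pi/(2\vartheta_0)$. The Hessian of $\varrho\cos\mu\vartheta$ has a single nonzero eigenvalue, $(1-\mu^2)\varrho^{-1}\cos\mu\vartheta<0$. Hence, for small $\epsilon>0$, $\varrho^{1+\epsilon}\cos\mu\vartheta$ is a positive supersolution of $A_{ij}\p_{ij}$ (cf.\ \cite{M}). As $|w|\le C\varrho$, the maximum principle for bounded solutions in $K\cap\{\varrho<\Lambda\}$ gives $|w|\le C\Lambda^{-\epsilon}\varrho^{1+\epsilon}$. Letting $\Lambda\to\infty$, we get $w=0$. This contradicts \eqref{flux}, because the modified flux satisfies $|\cJ(u^-e_1)|>|\cJ(u^+e_1)|=m$.

So all tangent cones are half-spaces. By convexity, $f\in C^1$ and $f'(0)=0$.

Next let $P_j\in\Omega$ tend to a point of $S$ where the slope is $p\in[0,s]$, and blow up at the scale $\dist(P_j,S)$. A limit is a Lipschitz solution $w$ in a half-space, vanishing on the boundary and satisfying \eqref{flux}. For $\tau$ parallel to the boundary, $w(\cdot+\tau)-w$ is a bounded solution of a linear uniformly elliptic equation in divergence form, with zero boundary values. It vanishes, by the boundary H\"older estimate at large scales. Thus $w$ depends only on the normal variable.

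The tangential velocity is then the upstream one, and the normal flux is $m\nu_1$ by \eqref{flux}. Since $\cJ$ is strictly monotone, only one state has these properties, namely $v(p)$. Hence $\nabla\varphi(P_j)\to v(p)$. We conclude that $\varphi$ is $C^1$ up to $S$ and
\begin{equation}\label{onS}
\nabla\varphi=v(f'),\qquad|\nabla\varphi|\le q(s)\qquad\text{on }S .
\end{equation}
In particular \eqref{rh} holds.

\medskip
\emph{Step 8. The far field.}
Let $p=\lim_{r\to\infty}f'(r)\in(0,s]$. Any limit of dilations with $\lambda\to\infty$ is a global flow past the sharp cone with the front $x=pr$. By Lemma \ref{open}(b), it has $Y_p=Z_p=0$. Evaluating $Y_p$ on the cone gives $\Theta(p)=\theta$, so $p=s$ by \eqref{s}, and the limit is $\varphi_s$.

Away from the front and the vertex the convergence is in $C^1$, up to the body. If $|P_j|\to\infty$ and $\dist(P_j,S)=o(|P_j|)$, the last blow-up argument of Step 7 gives $\nabla\varphi(P_j)\to v(s)$. This proves (i) and (iii).

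\medskip
\emph{Step 9. Removal of the truncation.}
Where $\chi=0$, put $(b_{ij})=D\cV(J)$. The equation $\p_rV_1=\p_xV_2$ becomes
\begin{equation}\label{teq}
b_{11}\Big(t_{rr}+\frac{N+1}rt_r\Big)-b_{12}\Big(2t_{xr}+\frac{N+1}rt_x\Big)+b_{22}t_{xx}=0 .
\end{equation}
Near an interior point of the axis, $t=\frac Nm\int_0^1J_1(x,\sigma r)\sigma^{N-1}d\sigma$ is smooth and even in $r$, and $b_{12}=O(r)$. If $r$ is read as the radius in $\R^{N+2}$, then \eqref{teq} is a uniformly elliptic equation with locally bounded coefficients. So $t$ obeys the strong maximum principle, on the axis as well.

\begin{lemma}\label{liou}
Let $\varphi$ be an axisymmetric solution of $\nabla\cdot\cJ(\nabla\varphi)=0$ in the whole exterior of a sharp or blunted cone, with the slip condition, bounded gradient, and $0\le t\le1$. Then $\nabla\varphi\equiv0$.
\end{lemma}

\begin{proof}
The function $t$ tends to zero at the body, except possibly at the vertex of the sharp cone. At the tip of a blunted cone this holds because $\nabla\varphi=0$ there, by symmetry and the slip condition.

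Suppose that $t(P_j)\to\sup t>0$. If the cone is blunted and $P_j$ is bounded, the supremum is attained at an interior point. In all other cases, dilate by $|P_j|$ and pass to a subsequence. The limit is a solution past the sharp cone whose $t$ attains the same supremum at an interior point on the unit sphere. Either way, the strong maximum principle makes $t$ a positive constant, which is impossible. Hence $t\equiv0$.
\end{proof}

Let the body be the sharp cone. By \eqref{lip} and Lemma \ref{liou}, the dilations of $\nabla\varphi$ with $\lambda\to0$ tend to zero, uniformly on the unit sphere up to the body. Thus $\nabla\varphi\to0$ at the vertex, and $\varphi\in C^1(\overline\Omega)$.

Suppose that $\sup|\nabla\varphi|>q(s)$. By \eqref{onS} and Step 8, the supremum is attained in $\Omega$ or at a smooth point of the cone. Differentiating the equation gives
\[
\p_i(A_{ij}\p_j|\nabla\varphi|^2)=2A_{ij}\p_{ik}\varphi\,\p_{jk}\varphi\ge0 .
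\]
On the cone the velocity points along a generator, and the normal is constant along generators. So differentiating the slip condition along a generator shows that the normal derivative of $|\nabla\varphi|^2$ vanishes. By the strong maximum principle and the Hopf lemma, $|\nabla\varphi|$ is constant, contrary to \eqref{onS}.

Therefore $|\nabla\varphi|\le q(s)<\bar q$. The truncation is inactive, $\varphi$ solves \eqref{eq}, and Theorem \ref{T1} is proved.

\section{Proof of Theorem \ref{T2}}

\emph{Step 1.} For each $d\ge1$, Steps 1--8 of Section 2 give a solution $\varphi^d$ of the truncated problem past the blunted cone. It is $C^1$ on $\overline\Omega$ and satisfies (i), (iii), and \eqref{onS}. The bound \eqref{lip} does not depend on $d$.

\medskip
\emph{Step 2.} Fix $R_0$ so that the body is conical outside the ball $\{|P|<R_0/2\}$. As $d\to\infty$ the front leaves every compact set, because $f(r)\le sr-d$. By \eqref{lip} and the $C^{1,\alpha}$ estimates, every sequence $d_j\to\infty$ has a subsequence along which $\nabla\varphi^{d_j}$ converges locally uniformly, up to the body. The limit satisfies the hypotheses of Lemma \ref{liou}, so it is zero. Hence there is $d_0\ge1$ such that
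\[
|\nabla\varphi^d|<q(s)\quad\text{in }\overline\Omega\cap\{|P|\le R_0\}\qquad\text{for all }d\ge d_0 .
\]

\medskip
\emph{Step 3.} For such $d$, a maximum of $|\nabla\varphi^d|$ larger than $q(s)$ could be attained only in $\Omega$ or on the conical part of the body. Step 9 of Section 2 excludes both cases. So $|\nabla\varphi^d|\le q(s)$, and the truncation is inactive. The velocity vanishes at the tip by symmetry and the slip condition. This proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}

\emph{Step 1.} Let $\varphi$ be a detached shock solution with convex $f$. Choose the truncation with $\sup|\nabla\varphi|<\bar q<c_*$. On $S$ we have $\nabla\varphi=v(f')$. So $p=\lim_{r\to\infty}f'(r)$ satisfies $0\le p<p_*$ and $q(p)<\bar q$.

Normalize the stream function by $\psi=0$ on the axis. Then $\psi=0$ on the body and $\psi=mr^N/N$ on $S$. Since $|\nabla\psi|\le Cr^{N-1}$, the function $t$ is bounded and $B(r)-f(r)\ge r/C$. In particular $p<\cot\theta$.

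\medskip
\emph{Step 2.} A subsequence of the dilations with $\lambda\to\infty$ converges to a Lipschitz solution in the sector $\{pr<x<r\cot\theta\}$. It has $t=1$ and $w=0$ on $x=pr$, and $t=0$ on the cone.

We claim that $0\le t\le1$. If $\sup t>1$ or $\inf t<0$, a further limit of dilations attains this value at an interior point with $r=1$. This contradicts the strong maximum principle for \eqref{teq}. The same principle then gives $t<1$ in the open sector. So the limit, extended by the upstream state, is a flow with the front $x=pr$.

\medskip
\emph{Step 3.} Lemma \ref{open}(c) gives $p>0$, and Lemma \ref{open}(b) gives $Y_p\equiv0$. On the cone this says $a_p(0)=\cot\theta$. Hence $\theta=\Theta(p)\in\cI$, and Theorem \ref{T3} is proved.

\end{document}
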